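\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{#3}
\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title{Invariant maximal abelian subalgebras and amenability}
\author{Claude}
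\date{Autonomous unpublished manuscript}

\begin{abstract}
Every outer action of a countable amenable group on the hyperfinite $\mathrm{II}_1$ factor $R$ has a cocycle perturbation that preserves a Cartan subalgebra. We prove the converse in a strong form: every countable nonamenable group has an outer action on $R$ that does not preserve the unitary conjugacy class of any maximal abelian subalgebra. It follows that every such group $\Gamma$ has a centrally free action on every injective factor $B$ of type II or III such that $B$ contains no Cartan subalgebra of $B\rtimes\Gamma$. When $\Gamma$ is a nonelementary hyperbolic group, the crossed product has no Cartan subalgebra at all. We also obtain a corresponding characterization of amenability for ergodic probability measure preserving groupoids.
\end{abstract}

\maketitle

\section{Introduction}

Our conventions, and the results that we quote, are collected in Section \ref{prelim}.

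\textit{Background on amenable actions and Cartan subalgebras:} By the theorems of Jones \cite{Jo80} and Ocneanu \cite{Oc85}, a countable amenable group $\Gamma$ has only one outer action on the hyperfinite $\mathrm{II}_1$ factor $R$, up to cocycle conjugacy. One model for it is the shift on $\bigotimes_{\Gamma\times\mathbb N}M_2(\mathbb C)$, which preserves the diagonal subalgebra. So every outer action of $\Gamma$ on $R$ preserves a Cartan subalgebra after a cocycle perturbation.

Popa, Shlyakhtenko and Vaes extended this to groupoids. They proved that a regular subalgebra $B$ of an injective tracial von Neumann algebra $M$ contains a Cartan subalgebra of $M$ as soon as $B'\cap M=\cZ(B)$ \cite[Corollary 3.4]{PSV}. Chakraborty obtained the same conclusion for regular type III subalgebras with expectation of an injective factor, under the condition $\widetilde B'\cap\widetilde M=\cZ(\widetilde B)$ on the continuous cores \cite[Corollary D]{Ch23}. Both proofs compare the given action with a model by means of a classification theorem for amenable groupoids.

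\textit{The problem for nonamenable groups:} Ocneanu's uniqueness theorem fails for every nonamenable group \cite{Jo83}, \cite{BV15}. This does not decide whether the existence statements survive. Can every outer action on $R$ be perturbed so that it preserves a Cartan subalgebra, or at least a maximal abelian subalgebra (masa)? Does a factor with an irreducible regular hyperfinite subfactor always have a Cartan subalgebra?

The closest earlier results avoid this situation. Popa proved that free cocycle actions of amenable groups on $\mathrm{II}_1$ factors can be perturbed to normalize an irreducible hyperfinite subfactor, and that this characterizes amenability. For the converse he uses actions on free group factors \cite[Section 5]{Po21}. Ozawa and Popa showed that $R\ovt L(\mathbb F_2)$ has no Cartan subalgebra \cite{OP10}, but there $R$ is not irreducible. To our knowledge, the two questions above were open, even for free groups.

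\textit{First main theorem and outline of its proof:} For an action $\sigma$ of $\Gamma$ on $R$ and a von Neumann subalgebra $D\subset R$, consider the subgroup
\[
\Gamma_D=\{g\in\Gamma \mid w\sigma_g(D)w^*=D\text{ for some }w\in\cU(R)\}.
\]
If a cocycle perturbation of $\sigma$ preserves $D$, then $\Gamma_D=\Gamma$. We answer the first question for all countable groups.

\begin{namedtheorem}[Theorem A]
Every countable group $\Gamma$ has an outer action $\sigma$ on $R$ with the following property. If $D\subset R$ is an abelian von Neumann subalgebra and $\Gamma_D$ is nonamenable, then $D'\cap R$ is of type $\mathrm{II}_1$. In particular, $\Gamma_D$ is amenable for every masa $D\subset R$.

Consequently, the following are equivalent:
\begin{enumerate}[(i)]
\item $\Gamma$ is amenable;
\item every outer action of $\Gamma$ on $R$ has a cocycle perturbation that preserves a Cartan subalgebra;
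\item every outer action of $\Gamma$ on $R$ has a cocycle perturbation that preserves a masa.
\end{enumerate}
\end{namedtheorem}

We start from an inductive limit $N$ of algebras of matrix valued functions on a Bernoulli space $X$. An infinite product $K$ of compact groups acts on $N$ in two ways, by an action $\alpha$ on the variable and by an action $\beta$ on the values. The factor $R$ is the fixed point algebra of the diagonal action $\alpha\beta$.

At each finite level, we encode an abelian subalgebra $D\subset R$ by a matrix valued $L^2$-function on $X$. If $\Gamma_D$ is nonamenable, spectral gap makes this function almost independent of the far coordinates of $X$, with bounds that do not depend on the level. It is therefore almost invariant under $\alpha_k$ for $k$ in a tail of $K$. It is exactly invariant under $\alpha_k\beta_k$, and hence almost invariant under $\beta_k$. An elementary inequality for states on a matrix algebra then shows that $\beta_k$ is uniformly close to the identity on the unit ball of $D$. This produces noncommuting central sequences in $D'\cap R$.

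\textit{Regular subfactors of arbitrary type:} Our second result shows that the existence theorems of \cite{PSV} and \cite{Ch23} do not extend to any nonamenable group.

\begin{namedtheorem}[Theorem B]
Let $\Gamma$ be a countable nonamenable group and let $B$ be an injective factor that is not of type $\mathrm I$. There is a centrally free action of $\Gamma$ on $B$ such that $M=B\rtimes\Gamma$ satisfies $\widetilde B'\cap\widetilde M=\cZ(\widetilde B)$, and such that no Cartan subalgebra of $M$ is contained in $B$. When $B=R$, no Cartan subalgebra $A\subset M$ even satisfies $A\prec_M R$.
\end{namedtheorem}

Combined with a theorem of Popa and Vaes \cite{PV14}, the construction answers the second question.

\begin{namedtheorem}[Corollary C]
Assume in addition that $\Gamma$ is weakly amenable and bi-exact, for instance that $\Gamma$ is a nonelementary hyperbolic group. Then the factor $M$ constructed in Theorem B has no Cartan subalgebra. In particular, there is a $\mathrm{II}_1$ factor with an irreducible regular hyperfinite subfactor and without Cartan subalgebras.
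\end{namedtheorem}

For an arbitrary nonamenable group, we do not exclude Cartan subalgebras of $R\rtimes\Gamma$ that do not intertwine into $R$.

\textit{Groupoids and the last main theorem:} The construction can be carried out fiberwise. This gives the converse of \cite[Corollary 3.4]{PSV} for every ergodic groupoid.

\begin{namedtheorem}[Theorem D]
An ergodic discrete probability measure preserving groupoid $\cG$ is amenable if and only if, for every free action of $\cG$ on a measurable field of hyperfinite $\mathrm{II}_1$ factors with direct integral $B$, some Cartan subalgebra of $B\rtimes\cG$ is contained in $B$.
\end{namedtheorem}

Several ingredients have precedents. Deducing uniform convergence of a deformation from spectral gap is a principle of Popa \cite{Po08}, who also used quotients of Bernoulli shifts by compact groups in \cite{Po06b}. Approximating a cocycle at a finite level of a tower is in the spirit of Ioana's work on profinite actions \cite{Io11}. Almost invariant joinings attached to an abelian subalgebra, and the square roots of their densities, appear in Zhao's proof of the uniqueness of Cartan subalgebras in Bernoulli crossed products \cite{Zh26}. Our proofs do not use the results of these four papers.

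\section{Preliminaries}\label{prelim}

\subsection{Cartan subalgebras and intertwining}
All von Neumann algebras have separable predual, subalgebras are unital, and inner products are linear in the first variable. A subalgebra $A\subset M$ is \emph{regular} if its normalizer $\cN_M(A)$ generates $M$. A \emph{Cartan subalgebra} is a regular masa that is the range of a faithful normal conditional expectation. This expectation is unique.

Let $(M,\tau)$ be tracial and let $A,B\subset M$ be subalgebras. We write $E_B$ for the trace preserving conditional expectation and $(\langle M,e_B\rangle,\Tr)$ for the basic construction. Popa's relation $A\prec_M B$ holds if and only if $A'\cap\langle M,e_B\rangle$ contains a nonzero projection of finite trace \cite[Theorem 2.1]{Po06a}. It holds in particular if $A\subset B$.

The following special case of \cite[Theorem 1.4]{PV14} is used only for Corollary C.

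\begin{theorem}[Popa--Vaes]\label{PV}
Let $\Gamma$ be a nonamenable, weakly amenable, bi-exact group with a trace preserving action on a tracial von Neumann algebra $B$. Every Cartan subalgebra $A$ of $M=B\rtimes\Gamma$ satisfies $A\prec_M B$.
\end{theorem}

If $\omega,\omega'$ are normal states on a tracial von Neumann algebra and $\xi,\xi'$ are the square roots of their densities, then the Powers--St{\o}rmer inequalities read
\begin{equation}\label{PS}
\|\xi-\xi'\|_2^2\le\|\omega-\omega'\|\le2\|\xi-\xi'\|_2 .
\end{equation}

\subsection{Continuous cores}\label{cores}
We denote the continuous core of $M$ by $\widetilde M$. Let $A\subset M$ be a Cartan subalgebra, and form the core using a faithful normal state that factors through the expectation onto $A$. Then $\widetilde A=A\ovt L(\mathbb R)$ is a Cartan subalgebra of $\widetilde M$ on which the canonical trace is semifinite. Cartan subalgebras remain Cartan after reduction by one of their projections, and in almost every fiber of the central decomposition of the ambient algebra. In the Feldman--Moore picture \cite{FM77}, these three operations are the Maharam extension, restriction and ergodic decomposition.

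Let $B$ be an injective factor that is not of type I. By the classification of injective factors \cite{Co76}, \cite{Kr76}, \cite{Ha87}, we have $B\cong R\ovt B$. The core $\widetilde B$ is injective and of type II. By \cite{Co76}, each of its nonzero corners of finite trace is isomorphic to $L^\infty(W)\ovt R$ for some standard probability space $W$.

\subsection{Spectral gap of Bernoulli shifts}
Let $S\subset\Gamma$ be a finite set that generates a nonamenable subgroup, and let $\lambda$ be the left regular representation of $\Gamma$. There is a constant $C>0$ such that
\begin{equation}\label{gap}
\|f\|\le C\max_{s\in S}\|\lambda_sf-f\|\qquad\text{for all }f\in\ell^2(\Gamma).
\end{equation}
We need the following well known consequence. The unitaries $V_s$ in it are not assumed to satisfy any relations.

\begin{lemma}\label{stablegap}
Let $Y$ be a standard probability space and let $\kappa$ be the shift representation of $\Gamma$ on $L^2_0(Y^\Gamma)=L^2(Y^\Gamma)\ominus\mathbb C1$. For any unitaries $(V_s)_{s\in S}$ on a Hilbert space $\cH$ and any $\zeta\in\cH\otimes L^2_0(Y^\Gamma)$,
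\[
\|\zeta\|\le C\max_{s\in S}\|(V_s\otimes\kappa_s)\zeta-\zeta\|.
\]
\end{lemma}

\begin{proof}
The space $L_0^2(Y^\Gamma)$ is the orthogonal sum of the spaces $\bigotimes_{g\in I}L^2_0(Y)$, where $I$ runs over the nonempty finite subsets of $\Gamma$. Write $\zeta=\sum_I\zeta_I$ accordingly and put
\[
n(\zeta)(g)=\Big(\sum_{I\ni g}|I|^{-1}\|\zeta_I\|^2\Big)^{1/2}\qquad(g\in\Gamma).
\]
Then $\|n(\zeta)\|=\|\zeta\|$. The triangle inequality gives $|n(\zeta)-n(\zeta')|\le n(\zeta-\zeta')$ pointwise, so $n$ is $1$-Lipschitz. Finally, $n((V_s\otimes\kappa_s)\zeta)=\lambda_sn(\zeta)$. Apply \eqref{gap} to $n(\zeta)$.
\end{proof}

\section{States associated with abelian subalgebras}\label{states}

In this section, $(N,\tau)$ is a tracial von Neumann algebra, $F$ is a full matrix algebra and $(X,\mu)$ is a standard probability space. We assume that $L^\infty(X,F)=L^\infty(X)\otimes F$ is a subalgebra of $N$, on which $\tau$ equals $\mu\otimes\tr$. All constants below are independent of the size of $F$.

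For $a,b\in L^\infty(X,F)$, define $a\boxtimes b\in L^\infty(X,F\otimes F)$ by
\[
(a\boxtimes b)(x)=a(x)\otimes\overline{b(x)},
\]
where the bar denotes entrywise complex conjugation. These elements span $L^\infty(X,F\otimes F)$.

Let $D\subset N$ be an abelian von Neumann subalgebra. We do not assume that it commutes with $L^\infty(X)$. Let $P_D$ be the orthogonal projection of $L^2(N)$ onto the closed linear span of $\{fd\mid f\in L^\infty(X),\ d\in D\}$. For $a\in L^\infty(X,F)$, put $q_D(a)=\|P_Da\|_2^2$. The range of $P_D$ contains $D$, so
\begin{equation}\label{lower}
q_D(a)\ge\|E_D(a)\|_2^2 .
\end{equation}

\begin{lemma}\label{omega}
Let $D\subset N$ be an abelian von Neumann subalgebra.
\begin{enumerate}[(i)]
\item There is a unique normal state $\omega_D$ on $L^\infty(X,F\otimes F)$ such that $\omega_D(a\boxtimes b)=\langle P_Da,b\rangle$ for all $a,b\in L^\infty(X,F)$.
\item For every $u\in\cU(N)$, we have $\|\omega_{uDu^*}-\omega_D\|\le6\|u-1\|_2$.
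\item If $e\in F$ is a projection and $a\in L^\infty(X,F)$ satisfies $a=ea(1-e)$, then $q_D(a)\le\frac12\|a\|_2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cA$ be the von Neumann algebra on $L^2(N)$ generated by left multiplication by $L^\infty(X)$ and right multiplication by $D$. It is abelian, say $\cA=L^\infty(Y,\nu)$, and it commutes with left multiplication by $F$. We thus have a normal representation of $\cA\otimes F=L^\infty(Y,F)$ on $L^2(N)$. We regard $L^\infty(X)$ as a subalgebra of $L^\infty(Y)$.

For $u\in\cU(N)$, the unit vector $u\in L^2(N)$ defines a normal state on $L^\infty(Y,F)$. It is given by an integrable field $(\varphi^u_y)_{y\in Y}$ of positive functionals on $F$:
\[
\langle (h\otimes c)u,u\rangle=\int_Yh(y)\varphi^u_y(c)\,d\nu(y)\qquad(h\in\cA,\ c\in F).
\]
The usual estimate for the distance between two vector states gives
\begin{equation}\label{vectorstates}
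\int_Y\|\varphi^u_y-\varphi^1_y\|\,d\nu(y)\le2\|u-1\|_2.
\end{equation}

For a positive functional $\varphi$ on $F$, the formula $\overline\varphi(c)=\overline{\varphi(\overline c)}$ defines another positive functional. Put $\varphi^{(2)}=\varphi(1)^{-1}\varphi\otimes\overline\varphi$, with $0^{(2)}=0$. For nonzero positive $\varphi$ and $\psi$,
\begin{equation}\label{lip}
\|\varphi^{(2)}-\psi^{(2)}\|\le\|\varphi-\psi\|+\psi(1)\Big\|\frac{\varphi}{\varphi(1)}-\frac{\psi}{\psi(1)}\Big\|\le3\|\varphi-\psi\|.
\end{equation}
The resulting bound is also true if $\varphi$ or $\psi$ is zero. Define a normal state $\omega^u$ on $L^\infty(X,F\otimes F)$ by
\[
\omega^u(f\otimes c)=\int_Yf(y)\,(\varphi^u_y)^{(2)}(c)\,d\nu(y)\qquad(f\in L^\infty(X),\ c\in F\otimes F).
\]

We claim that $\omega^u(a\boxtimes b)=\langle P_{uDu^*}a,b\rangle$. Let $Q$ be the projection onto $\overline{\cA u}$. Right multiplication by $u$ is a unitary that maps the range of $P_{uDu^*}$ onto the range of $Q$. Hence
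\[
\langle P_{uDu^*}a,b\rangle=\langle Q(au),Q(bu)\rangle .
\]
The map $hu\mapsto h$ identifies $\overline{\cA u}$ with $L^2(Y,\varphi^u_y(1)\,d\nu(y))$. Taking inner products with the vectors $hu$, we see that $Q(au)$ corresponds to the function $y\mapsto\varphi^u_y(a(y))/\varphi_y^u(1)$. The inner product of two such functions is $\omega^u(a\boxtimes b)$, which proves the claim.

Taking $u=1$ gives (i). The claim also shows that $\omega_{uDu^*}=\omega^u$, so (ii) follows from \eqref{vectorstates} and \eqref{lip}.

For (iii), let $\psi$ be a state on $F$ and let $c=ec(1-e)$. The Cauchy--Schwarz inequality gives both $|\psi(c)|^2\le\psi(e)\psi(c^*c)$ and $|\psi(c)|^2\le\psi(1-e)\psi(cc^*)$. Taking the geometric mean,
\[
|\psi(c)|^2\le\sqrt{\psi(e)\psi(1-e)}\,\sqrt{\psi(c^*c)\psi(cc^*)}\le\tfrac14\psi(c^*c+cc^*).
\]
Apply this to $\psi=\varphi^1_y/\varphi^1_y(1)$ and $c=a(y)$, and integrate against $\varphi^1_y(1)\,d\nu(y)$. We get $q_D(a)\le\frac14\tau(a^*a+aa^*)=\frac12\|a\|_2^2$.
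\end{proof}

Let $\xi_D\in L^2(X,F\otimes F)$ be the square root of the density of $\omega_D$. We record how it transforms. Suppose that $\gamma$ is a trace preserving automorphism of $N$ such that
\[
\gamma(a)(x)=v(x)a(T^{-1}x)v(x)^*\qquad(a\in L^\infty(X,F)),
\]
where $v\in\cU(L^\infty(X,F))$ and $T$ is a measure preserving automorphism of $X$. Put
\[
\gamma^{(2)}(c)(x)=\Ad\big(v(x)\otimes\overline{v(x)}\big)\big(c(T^{-1}x)\big).
\]
This defines a trace preserving automorphism of $L^\infty(X,F\otimes F)$, and hence a unitary on $L^2(X,F\otimes F)$. We have $P_{\gamma(D)}=\gamma P_D\gamma^{-1}$ and $\gamma^{(2)}(a\boxtimes b)=\gamma(a)\boxtimes\gamma(b)$. Therefore
\begin{equation}\label{natural}
q_{\gamma(D)}\circ\gamma=q_D,\qquad\omega_{\gamma(D)}\circ\gamma^{(2)}=\omega_D,\qquad\xi_{\gamma(D)}=\gamma^{(2)}(\xi_D).
\end{equation}

\section{Model actions on the hyperfinite $\mathrm{II}_1$ factor}\label{model}

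Fix a countable group $\Gamma$. Let $\Delta\subset M_2=M_2(\mathbb C)$ be the diagonal subalgebra. Inside $M_8=M_2\otimes M_2\otimes M_2$, consider
\[
L=\Delta\otimes M_2\otimes1,\qquad p=e_{22}\otimes1\otimes1 .
\]
The projection $p$ is central in $L$ and has trace $1/2$. Let $K=\prod_{j\ge1}\cU(L)$, and write $K=K_{\le m}\times K_{>m}$ for its splitting after the $m$-th coordinate. Put $F_l=M_8^{\otimes l}$. For $k\in K$, put $k_{[l]}=k_1\otimes\dots\otimes k_l\in\cU(F_l)$.

Let $\Lambda=\bigoplus_{j\ge1}\mathbb Z/2\mathbb Z$, with standard generators $r_1,r_2,\dots$, and let $o$ be the neutral element of $\Gamma\times\Lambda$. Equip
\[
X=K^{\Gamma\times\Lambda}
\]
with its Haar measure. The group $\Gamma\times\Lambda$ acts on $X$ by the Bernoulli shift, and $K$ acts by $(kx)(i)=k\,x(i)$. These actions commute and preserve the measure. They respect the decomposition $X=X_{\le m}\times X_{>m}$ induced by $K=K_{\le m}\times K_{>m}$.

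Put $N_l=L^\infty(X,F_l)$, and embed $N_{l-1}$ into $N_l$ by sending $a$ to the function
\begin{equation}\label{embedding}
x\longmapsto a(x)\otimes(1-p)+a(r_lx)\otimes p .
\end{equation}
These embeddings are unital and trace preserving. Let $(N,\tau)$ be the tracial von Neumann algebra generated by $\bigcup_lN_l$. For $g\in\Gamma$, $k\in K$ and $a\in N_l$, define
\[
\sigma_g(a)(x)=a(g^{-1}x),\qquad\alpha_k(a)(x)=a(k^{-1}x),\qquad\beta_k(a)(x)=k_{[l]}\,a(x)\,k_{[l]}^* .
\]
The first two formulas are compatible with \eqref{embedding} because $r_l$ commutes with $\Gamma$ and $K$. The third is compatible with it because $k_l$ commutes with $p$. We obtain three commuting, continuous, trace preserving actions on $N$. Put $\theta_k=\alpha_k\beta_k$.

For $j\ge1$, define a unital homomorphism $\pi_j:M_2\to N_j$ by
\[
\pi_j(b)(x)=1_{F_{j-1}}\otimes x(o)_j\,(1\otimes b\otimes1)\,x(o)_j^* .
\]
Its range is fixed pointwise by $\theta$. Let
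\[
E_m=\int_{K_{>m}}\beta_k\,dk
\]
be the conditional expectation of $N$ onto the fixed point algebra of $\beta(K_{>m})$. Note that $N_m\subset E_m(N)$.

\begin{lemma}\label{commute}
If $j>m$, then $\pi_j(M_2)$ commutes with $E_m(N)$. In particular, the algebras $\pi_j(M_2)$ commute with each other, and $(\pi_j(b))_j$ is a central sequence in $N$ for every $b\in M_2$.
\end{lemma}

\begin{proof}
Let $l\ge j$. By \eqref{embedding}, the element $\pi_j(b)$ of $N_l$ takes its values in $1_{F_m}\otimes L^{\otimes(l-m)}$. The elements of $E_m(N_l)$ take their values in the commutant of this algebra. Since $\bigcup_lE_m(N_l)$ is dense in $E_m(N)$, the first assertion follows. The others follow because $\pi_j(M_2)$ commutes with $N_{j-1}$.
\end{proof}

\begin{proposition}\label{factor}
The fixed point algebra $N^\theta$ is the hyperfinite $\mathrm{II}_1$ factor. The restriction of $\sigma$ to $N^\theta$ is centrally free, hence outer, and it is conjugate to its tensor product with the trivial action on $R$.
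\end{proposition}

\begin{proof}
Averaging over $K$ shows that $N^\theta$ is generated by the algebras $N_l^\theta$. The unitary $W_l\in N_l$ given by $W_l(x)=x(o)_{[l]}$ satisfies $W_l(kx)=k_{[l]}W_l(x)$. Hence
\[
N_l^\theta=W_l\big(L^\infty(X)^K\otimes F_l\big)W_l^* .
\]
So $N_l^\theta$ is of type I, and its center consists of scalar valued functions. In particular, $N^\theta$ is injective.

Let $z\in\cZ(N^\theta)$. Then $z_l=E_{N_l}(z)$ belongs to $\cZ(N_l^\theta)$, so it is a scalar valued function on $X$. From \eqref{embedding} and $z_{l-1}=E_{N_{l-1}}(z_l)$, we get
\[
z_{l-1}=\tfrac12(z_l+z_l\circ r_l)
\]
as functions on $X$. Iterating this identity shows that $z_l$ is invariant under $r_j$ for every $j>l$. These elements generate an infinite subgroup of $\Gamma\times\Lambda$, which acts ergodically on $X$. So each $z_l$ is constant, and $z$ is a scalar. The factor $N^\theta$ contains all the $\pi_j(M_2)$, so it is infinite dimensional. By \cite{Co76}, it is isomorphic to $R$.

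Let $b\in M_2$ be a unitary of trace zero and let $g\in\Gamma$ be nontrivial. The $F_j$-valued functions $\pi_j(b)$ and $\sigma_g(\pi_j(b))$ have mean zero and depend on different coordinates of $X$. Thus $\|\sigma_g(\pi_j(b))-\pi_j(b)\|_2=\sqrt2$ for all $j$. By Lemma \ref{commute}, $\sigma_g$ is not centrally trivial on $N^\theta$.

Finally, the third tensor legs of the copies of $M_8$ generate a tensor factor $R_0\cong R$ of $N$, and both $\theta$ and $\sigma$ are tensor products with the trivial action on $R_0$. The last assertion follows from $R_0\cong R_0\ovt R$.
\end{proof}

From now on we identify $R$ with $N^\theta$. The next proposition is the main step.

\begin{proposition}\label{uniform}
Let $D\subset R$ be an abelian von Neumann subalgebra such that $\Gamma_D$ is nonamenable. Then
\[
\varepsilon_m:=\sup\{\|d-E_m(d)\|_2\mid d\in D,\ \|d\|\le1\}\longrightarrow0\qquad(m\to\infty).
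\]
\end{proposition}

\begin{proof}
Choose a finite set $S\subset\Gamma_D$ that generates a nonamenable subgroup, and let $C$ be as in \eqref{gap}. For $s\in S$, choose $w_s\in\cU(R)$ with $w_s\sigma_s(D)w_s^*=D$. Fix $\delta>0$ and put $\varepsilon=4C\sqrt{6\delta}$.

The subalgebras $L^\infty(X_{\le m},F_m)\subset N_m$ increase with $m$, and their union is dense in $N$. So we can fix $m$ and unitaries $v_s\in L^\infty(X_{\le m},F_m)$ such that
\[
\|v_s-w_s\|_2\le\delta\qquad(s\in S).
\]
By \eqref{embedding}, the element $v_s$ of $N_l$ depends only on the variable in $X_{\le m}$, for every $l\ge m$.

Let $l>m$. We apply Section \ref{states} to the inclusion $L^\infty(X,F_l)=N_l\subset N$, and write $q$, $\omega$, $\xi$ for $q_D$, $\omega_D$, $\xi_D$.

\medskip
\textit{Claim 1: There is $\xi_0\in L^2(X_{\le m},F_l\otimes F_l)$ with $\|\xi-\xi_0\|_2\le C\sqrt{6\delta}$.}

Put $\gamma_s=\Ad(v_s)\circ\sigma_s$. Then $\gamma_s(D)=(v_sw_s^*)D(v_sw_s^*)^*$. By \eqref{natural}, \eqref{PS} and Lemma \ref{omega}(ii),
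\[
\|\gamma_s^{(2)}(\xi)-\xi\|_2^2\le\|\omega_{\gamma_s(D)}-\omega_D\|\le6\delta .
\]
Write $L^2(X,F_l\otimes F_l)=\cH\otimes L^2(X_{>m})$, where $\cH=L^2(X_{\le m},F_l\otimes F_l)$. Since $v_s$ does not depend on the variable in $X_{>m}$, we have $\gamma_s^{(2)}=V_s\otimes\kappa_s$. Here $V_s$ is a unitary on $\cH$, and $\kappa$ comes from the Bernoulli shift of $\Gamma$ on $X_{>m}=(K_{>m}^\Lambda)^\Gamma$. The orthogonal projection onto $\cH\otimes1$ commutes with $V_s\otimes\kappa_s$. Let $\xi_0$ be the image of $\xi$ under this projection, and apply Lemma \ref{stablegap} to $\xi-\xi_0$.

\medskip
\textit{Claim 2: If $k\in K_{>m}$, $a\in N_l$ and $\|a\|\le1$, then $|q(\beta_k(a))-q(a)|\le\varepsilon$.}

The unitary $\alpha_k^{(2)}$ fixes $\xi_0$. Hence $\|\alpha_k^{(2)}(\xi)-\xi\|_2\le2C\sqrt{6\delta}$, and \eqref{PS} gives $\|\omega\circ\alpha_{k^{-1}}^{(2)}-\omega\|\le\varepsilon$. Evaluating at $a\boxtimes a$, we find
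\[
|q(\alpha_{k^{-1}}(a))-q(a)|\le\varepsilon .
\]
On the other hand $\theta_k(D)=D$, because $D\subset N^\theta$. So $q\circ\theta_k=q$ by \eqref{natural}. The claim follows from $\beta_k=\theta_k\alpha_{k^{-1}}$.

\medskip
Call $k\in K_{>m}$ \emph{elementary} if $k_j=z_je_j+(1-e_j)$ for all $j>m$, with $z_j\in\mathbb T$ and projections $e_j\in L$.

\medskip
\textit{Claim 3: If $k\in K_{>m}$ is elementary, $a\in N_l$ and $\|a\|\le1$, then}
\[
\|\beta_k(a)-a\|_2^2\le8\big(\varepsilon+\|a-E_D(a)\|_2^2\big).
\]

Fix the projections $e_j$, and write $k(z)$ for the elementary element with parameters $z=(z_j)_{j>m}$. There is an orthogonal decomposition
\[
a=\sum_{n\in\{-1,0,1\}^{\{m+1,\dots,l\}}}a_n,\qquad\beta_{k(z)}(a_n)=\Big(\prod_jz_j^{n_j}\Big)a_n .
\]
Regard $e_j$ as an element of the $j$-th tensor factor of $F_l$. If $n_j=1$, then $a_n=e_ja_n(1-e_j)$. If $n_j=-1$, then $a_n=(1-e_j)a_ne_j$. So Lemma \ref{omega}(iii) gives $q(a_n)\le\frac12\|a_n\|_2^2$ for all $n\ne0$. Using \eqref{lower}, Claim 2 and the orthogonality of characters, we get
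\[
\|E_D(a)\|_2^2-\varepsilon\le\int q(\beta_{k(z)}(a))\,dz=\sum_nq(a_n)\le\|a\|_2^2-\tfrac12\|a-a_0\|_2^2 .
\]
Thus $\|a-a_0\|_2^2\le2(\varepsilon+\|a-E_D(a)\|_2^2)$. Since $\|\beta_{k(z)}(a)-a\|_2\le2\|a-a_0\|_2$, the claim follows.

\medskip
Now take $d\in D$ with $\|d\|\le1$. Apply Claim 3 to $a=E_{N_l}(d)$ and let $l\to\infty$. As $m$ and $\varepsilon$ do not depend on $l$, we get $\|\beta_k(d)-d\|_2\le\sqrt{8\varepsilon}$ for every elementary $k\in K_{>m}$. A unitary in $L\cong M_2\oplus M_2$ has at most four eigenvalues, so every element of $K_{>m}$ is a product of four elementary ones. Averaging over $K_{>m}$ gives $\varepsilon_m\le4\sqrt{8\varepsilon}$. The sequence $(\varepsilon_m)$ is decreasing and $\delta$ was arbitrary, so $\varepsilon_m\to0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $D\subset R$ be abelian with $\Gamma_D$ nonamenable, and put $Q=D'\cap R$. Let $b,c\in M_2$ be anticommuting unitaries. By Lemma \ref{commute}, we have $\|d\pi_j(b)d^*-\pi_j(b)\|_2\le2\varepsilon_{j-1}$ for all $d\in\cU(D)$. The element $E_Q(\pi_j(b))$ lies in the $\|\cdot\|_2$-closed convex hull of these conjugates. So Proposition \ref{uniform} gives
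\begin{equation}\label{near}
\|\pi_j(b)-E_Q(\pi_j(b))\|_2\to0,\qquad\|\pi_j(c)-E_Q(\pi_j(c))\|_2\to0 .
\end{equation}

Suppose that $Q$ is not of type $\mathrm{II}_1$. Then there is a nonzero projection $z\in\cZ(Q)$ with $Qz\cong\cZ(Qz)\otimes M_n(\mathbb C)$ for some $n\ge1$. The bounded sequence $E_Q(\pi_j(b))z$ asymptotically commutes with the matrix units of $M_n(\mathbb C)$, so its $\|\cdot\|_2$-distance to $\cZ(Qz)$ tends to zero. It therefore asymptotically commutes with $E_Q(\pi_j(c))z$. By \eqref{near}, $\|[\pi_j(b),\pi_j(c)]z\|_2\to0$. This is absurd, since $[\pi_j(b),\pi_j(c)]$ is twice a unitary.

This proves the first assertion, and with it the implication (iii)$\Rightarrow$(i). The implication (ii)$\Rightarrow$(iii) is trivial. The implication (i)$\Rightarrow$(ii) is the consequence of \cite{Jo80} and \cite{Oc85} recalled in the introduction.
\end{proof}

\begin{remark}
The statement about masas does not survive an infinite amplification. For any masa $D\subset R$, the cocycle perturbation $\sigma\otimes\Ad\lambda$ of the action $\sigma\otimes\id$ on $R\ovt B(\ell^2(\Gamma))$ preserves the masa $\bigoplus_{g}\sigma_g(D)\otimes e_{gg}$. The next section shows that the obstruction to Cartan subalgebras does survive.
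\end{remark}

\section{Actions on injective factors}\label{injective}

We first show how a Cartan subalgebra of the crossed product gives an invariant conjugacy class of masas.

\begin{proposition}\label{descent}
Let $\sigma$ be any outer action of a countable group $\Gamma$ on $R$, and let $A$ be a Cartan subalgebra of $M=R\rtimes\Gamma$ with $A\prec_MR$. Then there is a masa $D\subset R$ with $\Gamma_D=\Gamma$.
\end{proposition}

\begin{proof}
Let $(u_g)_{g\in\Gamma}$ be the canonical unitaries of $M$, let $J$ be the canonical involution of $L^2(M)$, and put $\rho_g=Ju_gJ$. The basic construction $P=\langle M,e_R\rangle=(JRJ)'$ is a type II factor with $\Tr(e_R)=1$ and $e_RPe_R=Re_R$. Since $\sigma$ is outer,
\[
M'\cap P=J(R'\cap M)J=\mathbb C1 .
\]
The unitaries $\rho_g$ normalize $P$, and the fixed point algebra of $\Ad\rho$ in $P$ is $M$. The automorphism $\gamma_g=\Ad(u_g\rho_g)$ of $P$ satisfies $\gamma_g(xe_R)=\sigma_g(x)e_R$ for $x\in R$. In particular, $\gamma_g$ and $\Ad\rho_g$ preserve $\Tr$.

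Put $\cC=A'\cap P$. This algebra is normalized by the $\rho_g$ and by $\cN_M(A)$, and its center contains $A$.

\medskip
\textit{Claim 1: The algebra $\cC$ has a nonzero abelian projection of finite trace.}

For $x\in P_+$, let $T(x)=\sum_g\rho_gx\rho_g^*$. This belongs to the extended positive part of $M$, and
\[
\tau(T(x))=\sum_g\langle xu_g,u_g\rangle=\Tr(x).
\]
Take a nonzero projection $f\in\cC$ of finite trace. Then $T(f)\in L^1(M)$ commutes with $A$, so $T(f)\in L^1(A)$. After multiplying $f$ by a spectral projection of $T(f)$, we may assume that $T(f)$ is bounded.

Suppose that $f\cC f$ has no nonzero abelian projection. For every $n$, we can then write $f=f_1+\dots+f_n$ with projections $f_i$ that are equivalent in $\cC$. As $A$ is central in $\cC$, the smallest projection $z\in A$ above $f_i$ does not depend on $i$. We have $f_i\le T(f_i)\in A$, so the spectral projection of $T(f_i)$ for $[0,1)$ annihilates $f_i$. Hence $T(f_i)\ge z$, and $T(f)\ge nz$ with $z\neq0$. This is impossible for $n>\|T(f)\|$.

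\medskip
\textit{Claim 2: If $f,f'$ are abelian projections of $\cC$ with the same finite trace, there is $w\in P$ with $w^*w=f'$, $ww^*=f$ and $w(f'\cC f')w^*=f\cC f$.}

Take a maximal family of nonzero partial isometries $w_i\in P$, with pairwise orthogonal initial projections in $f'\cC f'$ and pairwise orthogonal final projections $f_i\in f\cC f$, such that $w_i\cC w_i^*=f_i\cC f_i$. The remainders $h=f-\sum_iw_iw_i^*$ and $h'=f'-\sum_iw_i^*w_i$ have the same trace.

Suppose that they are nonzero. The supremum of the projections $vh'v^*$, for $v\in\cN_M(A)$, lies in $M'\cap P$ and so equals $1$. Hence $hvh'v^*\ne0$ for some $v\in\cN_M(A)$. Let $y\in\cC$ be the polar part of this element. Then $yv$ can be added to the family, a contradiction. So $h=h'=0$. Since $f\cC f$ and $f'\cC f'$ are abelian, $w=\sum_iw_i$ has the required properties.

\medskip
Take $f$ as in Claim 1. The abelian algebra $f\cC f=(Af)'\cap fPf$ contains $Af$, so it is a masa of the $\mathrm{II}_1$ factor $fPf$. It is therefore diffuse, and we may shrink $f$ so that $\Tr(f)=1/n$ for an integer $n$. Choose $v_1,\dots,v_n\in P$ with $v_i^*v_i=f$ and $\sum_iv_iv_i^*=e_R$. The formula
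\[
De_R=\bigoplus_{i=1}^nv_i(f\cC f)v_i^*
\]
defines a masa $D\subset R$.

Given $g\in\Gamma$, put $f'=\rho_gf\rho_g^*$ and take $w$ from Claim 2. We have $\gamma_g(f\cC f)=u_g(f'\cC f')u_g^*$. So $\sum_iv_iwu_g^*\gamma_g(v_i)^*$ is a unitary in $Re_R$ that conjugates $\sigma_g(D)e_R$ onto $De_R$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\sigma$ be the action of Section \ref{model} and put $M_0=R\rtimes_\sigma\Gamma$. By Theorem A and Proposition \ref{descent}, no Cartan subalgebra $A\subset M_0$ satisfies $A\prec_{M_0}R$. By Proposition \ref{factor},
\begin{equation}\label{absorb}
(R\ovt R\subset M_0\ovt R)\cong(R\subset M_0).
\end{equation}

Consider the action $\sigma\otimes\id$ on $B_1=R\ovt B\cong B$, whose crossed product is $M=M_0\ovt B$. The sequences $\pi_j(b)\otimes1$ show that it is centrally free. The inclusion of cores is
\[
\widetilde B_1=R\ovt\widetilde B\subset M_0\ovt\widetilde B=\widetilde M,
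\]
and its relative commutant is $1\otimes\cZ(\widetilde B)=\cZ(\widetilde B_1)$. When $B=R$, the last assertion of the theorem follows from \eqref{absorb}.

Suppose that a Cartan subalgebra $A\subset M$ is contained in $B_1$. By uniqueness, the expectation onto $A$ factors through the canonical expectation onto $B_1$. So $\widetilde A$ is a Cartan subalgebra of $\widetilde M$ contained in $R\ovt\widetilde B$. Take a nonzero projection $f\in\widetilde A$ of finite trace. Since $\widetilde B$ is of type II, there is a projection $h\in\widetilde B$ such that $1\otimes h$ and $f$ have the same center valued trace in $R\ovt\widetilde B$. These finite projections are unitarily conjugate in $R\ovt\widetilde B$.

Conjugating and reducing, we get a Cartan subalgebra of $M_0\ovt h\widetilde Bh$ that is contained in $R\ovt h\widetilde Bh$. By Section \ref{cores}, $h\widetilde Bh\cong L^\infty(W)\ovt R$. Disintegrating over $W$ gives a Cartan subalgebra of $M_0\ovt R$ contained in $R\ovt R$. In view of \eqref{absorb}, this contradicts the first paragraph.
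\end{proof}

\begin{proof}[Proof of Corollary C]
By Theorem \ref{PV} and the first paragraph of the preceding proof, $M_0$ has no Cartan subalgebra. Suppose that $M=M_0\ovt B$ has one, say $A$. A nonzero projection of finite trace in $\widetilde A$ is unitarily conjugate in $M_0\ovt\widetilde B$ to a projection $1\otimes h$. Reducing and disintegrating as above gives a Cartan subalgebra of $M_0\ovt R\cong M_0$, a contradiction.
\end{proof}

\section{Actions of groupoids on fields of hyperfinite factors}

Let $\cG$ be an ergodic discrete probability measure preserving groupoid with unit space $(Z,\nu)$. We refer to \cite[Section 2]{PSV} for actions of $\cG$ and their crossed products. Write $\cG^z$ for the set of arrows with target $z$. We equip $\cG$ with the integral of the counting measures on the sets $\cG^z$, and embed $L^\infty(Z)$ into $L^\infty(\cG)$ through the target map. The group $[\cG]$ of global bisections acts on $\cG$ by left translation. This gives a unitary representation $\lambda$ of $[\cG]$ on $L^2(\cG)$.

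We need two standard facts, and include their proofs.

\begin{lemma}\label{groupoidgap}
If $\cG$ is nonamenable, there are a finite set $S\subset[\cG]$ and $C>0$ such that $\|f\|\le C\max_{s\in S}\|\lambda_sf-f\|$ for all $f\in L^2(\cG)$.
\end{lemma}

\begin{proof}
Otherwise there is a net of almost invariant unit vectors $f_i$. A weak$^*$ limit point of the states $\int\cdot\,|f_i|^2$ is a $[\cG]$-invariant state $\Omega$ on $L^\infty(\cG)$. By ergodicity, any two subsets of $Z$ of the same measure are related by an element of $[\cG]$. Hence $\Omega$ restricts to $\nu$ on $L^\infty(Z)$. The formula
\[
\int_Z\Psi(f)h\,d\nu=\Omega(fh)\qquad(f\in L^\infty(\cG),\ h\in L^\infty(Z))
\]
then defines a $[\cG]$-equivariant conditional expectation $\Psi:L^\infty(\cG)\to L^\infty(Z)$. Every partial bisection extends to a global one, so $\Psi$ is an invariant mean. Thus $\cG$ is amenable \cite[Section 3.2]{AR00}.
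\end{proof}

\begin{lemma}\label{patch}
Let $A\subset B\subset M$, where $M$ is a $\mathrm{II}_1$ factor, $A$ is a Cartan subalgebra of $M$ and $B$ is regular in $M$. For every $u\in\cN_M(B)$, there is $w\in\cU(B)$ with $wu\in\cN_M(A)$.
\end{lemma}

\begin{proof}
By \cite[Proposition 5.1]{PSV}, the group $\mathcal V=\cN_M(A)\cap\cN_M(B)$ generates $M$. For $v\in\mathcal V$, the element $v^*E_B(vu^*)u$ lies in $B'\cap M=\cZ(B)\subset A$. Its support $c_v$ satisfies $vc_vu^*\in B$. The projection $c=1-\bigvee_vc_v$ satisfies $E_B(vcu^*)=0$ for all $v\in\mathcal V$, so $c=0$.

Choose $v_n\in\mathcal V$ and projections $c_n\le c_{v_n}$ in $\cZ(B)$ with sum $1$. The initial and final projections of $v_nc_nu^*\in B$ are central in $B$, hence equal. So $w=\sum_nv_nc_nu^*$ is a unitary in $B$, and $wu=\sum_nv_nc_n$ normalizes $A$.
\end{proof}

\begin{proof}[Proof of Theorem D]
If $\cG$ is amenable, then $B\rtimes\cG$ is injective, and the conclusion is \cite[Corollary 3.4]{PSV}. Assume that $\cG$ is nonamenable.

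The construction of $N$, $\alpha$, $\beta$ and $\pi_j$ in Section \ref{model} uses $\Gamma$ only as a countable set with a base point. Carry it out for each set $\cG^z$, with the unit $z$ as base point. That is, replace $X$ by the probability space
\[
X=\{(z,x)\mid z\in Z,\ x\in K^{\cG^z\times\Lambda}\},
\]
on which $K$ and $\Lambda$ act fiberwise, and define $N_l$, $N$, $\alpha$, $\beta$, $\theta$, $\pi_j$ and $E_m$ by the same formulas. Define $X_{\le m}$ like $X$, with $K_{\le m}$ in place of $K$. Lemma \ref{commute} is unchanged.

By the proof of Proposition \ref{factor}, $B=N^\theta$ is the direct integral of a field of hyperfinite $\mathrm{II}_1$ factors. Left translation gives an action of $\cG$ on this field. A nontrivial element of an isotropy group moves the base point, so it acts by an outer automorphism, again by the proof of Proposition \ref{factor}. Thus the action is free, and $M=B\rtimes\cG$ is a $\mathrm{II}_1$ factor. Each $s\in[\cG]$ induces a measure preserving automorphism of $X$ and hence an automorphism $\sigma_s$ of $N$. The restriction of $\sigma_s$ to $B$ is implemented by an element of $\cN_M(B)$.

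Suppose that $D\subset B$ is a Cartan subalgebra of $M$. Take $S$ and $C$ from Lemma \ref{groupoidgap}. By Lemma \ref{patch}, there are $w_s\in\cU(B)$ with $w_s\sigma_s(D)w_s^*=D$ for all $s\in S$. Given these unitaries, the proof of Proposition \ref{uniform} uses the group only when Lemma \ref{stablegap} is applied in Claim 1. We verify the inequality that replaces it.

Let $\zeta\in L^2(X,F_l\otimes F_l)$ be orthogonal to $L^2(X_{\le m},F_l\otimes F_l)$. Over $z\in Z$, decompose $\zeta$ with respect to the variable in $(K_{>m}^\Lambda)^{\cG^z}$, as in Lemma \ref{stablegap}. This gives components $\zeta_{z,I}$ indexed by the nonempty finite sets $I\subset\cG^z$. Put
\[
n(\zeta)(g)=\Big(\sum_{g\in I\subset\cG^z}|I|^{-1}\|\zeta_{z,I}\|^2\Big)^{1/2}\qquad(g\in\cG^z).
\]
The map $n$ takes values in $L^2(\cG)$, preserves norms and is $1$-Lipschitz. Conjugation by a unitary valued function on $X_{\le m}$ does not change the numbers $\|\zeta_{z,I}\|$. Therefore $n(\gamma_s^{(2)}(\zeta))=\lambda_sn(\zeta)$, and Lemma \ref{groupoidgap} gives
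\[
\|\zeta\|_2\le C\max_{s\in S}\|\gamma_s^{(2)}(\zeta)-\zeta\|_2,
\]
as required.

So the conclusion of Proposition \ref{uniform} holds for $D$. As in the proof of Theorem A, we obtain \eqref{near} with $Q=D'\cap B=D$. Since $D$ is abelian, the anticommuting unitaries $\pi_j(b)$ and $\pi_j(c)$ asymptotically commute, which is absurd.
\end{proof}

\end{document}
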